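\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\usepackage[letterpaper,margin=1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{quest}[lemma]{Question}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\matH}{\mathbb{H}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Qtr}{\mathbb{Q}^{\mathrm{tr}}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calV}{\mathcal{V}}
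\newcommand{\ii}{\sqrt{-1}\,}

\title[Geometric boundaries of bounded volume]{Counting geometrically bounding hyperbolic 3--manifolds\\ of bounded volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if a long Dehn filling of a hyperbolic $3$-manifold bounds geometrically, even after passing to a finite cover, then each filling slope is the mirror image of another one. In particular, only finitely many fillings of a given cusp, and only finitely many manifolds of volume $\leq 3.66$, bound geometrically. We also prove that, for every $v$, only finitely many hyperbolic $3$-manifolds of volume $\leq v$ are totally geodesic in $4$-manifolds assembled from arithmetic and Coxeter pieces.

\medskip
\noindent\textit{2020 AMS Classification:} 57K32, 57R90, 11G50.
\end{abstract}

\maketitle

\section{Introduction}

All hyperbolic manifolds below are complete, connected, orientable and of finite volume, unless we say otherwise. A hyperbolic $3$-manifold \emph{bounds geometrically} if it is the totally geodesic boundary of a hyperbolic $4$-manifold. It \emph{virtually bounds} if one of its finite covers bounds geometrically. Neither manifold is required to be compact.

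Kolpakov and Riolo \cite{KR} found at least $v^{Cv}$ geometric boundaries of volume $\leq v$ for large $v$, all with systole bounded away from zero; see \cite{CK,KRiS} for later counts in other dimensions. They left open the opposite regime, in which the volume stays bounded and the systole tends to zero.

\begin{quest}[{\cite[Question 1.6]{KR}}]\label{quest:KR}
Is there a $v$ such that infinitely many hyperbolic $3$-manifolds of volume $\leq v$ bound geometrically?
\end{quest}

By the theory of J{\o}rgensen and Thurston, this is a question about Dehn fillings. Long and Reid \cite{LR} showed that a closed geometric boundary has integral $\eta$-invariant, which by \cite{MN} rules out infinitely many fillings of a knot. Kolpakov, Reid and Riolo \cite{KRR} obtained an obstruction from cusp shapes, which rules out every other twist knot. These results do not give finiteness for the fillings of a cusp, and do not apply to finite covers.

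Let $T_1,\ldots,T_k$ be sections of some of the cusps of a hyperbolic $3$-manifold $N$. Each is a Euclidean torus, oriented as a boundary component of $N$. For $i\neq j$, a \emph{mirror} from $T_i$ to $T_j$ is a linear isomorphism $H_1(T_i;\Q)\to H_1(T_j;\Q)$ which is an orientation-reversing similarity. A mirror takes slopes to slopes. Our main result is the following

\begin{thm}\label{thm:main}
Given $N$ and $T_1,\ldots,T_k$, there are $L>0$ and a finite set $\Phi$ of mirrors with the following property. If the slopes $s_1,\ldots,s_k$ are all longer than $L$ and the Dehn filling $N(s_1,\ldots,s_k)$ virtually bounds, then for every $i$ there are $j\neq i$ and a mirror $\varphi\in\Phi$ from $T_i$ to $T_j$ such that $s_j=\varphi(s_i)$.
\end{thm}

There is no hypothesis here on the $4$-manifold. Write $v_8=3.6638\ldots$ for the volume of the regular ideal octahedron. Closed geodesics will always be primitive.

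\begin{cor}\label{cor:finite}
The following hold.
\begin{enumerate}
\item Given a cusp of a hyperbolic $3$-manifold, only finitely many Dehn fillings of that cusp virtually bound.
\item If $v<v_8$, only finitely many hyperbolic $3$-manifolds of volume $\leq v$ virtually bound.
\item For every $v$ there are $\varepsilon,C>0$ such that, if $M$ virtually bounds and $\Vol(M)\leq v$, then for each closed geodesic of length $\ell<\varepsilon$ in $M$ there is another one of length between $\ell/C$ and $C\ell$.
\end{enumerate}
\end{cor}

For instance, (1) applies to the surgeries on the figure-eight knot and to the twist knots. Part (2) gives a negative answer to Question \ref{quest:KR} below $v_8$; note that there are already infinitely many manifolds of volume $\leq2.03$.

For larger volumes we obtain a counting result. Let $c(v)$ be the largest number of cusps of a hyperbolic $3$-manifold of volume $\leq v$.

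\begin{cor}\label{cor:count}
Fix $v\geq2.03$ and let $\varepsilon\to0$. The number of hyperbolic $3$-manifolds with volume $\leq v$ and systole $\geq\varepsilon$ is at least a constant times $\varepsilon^{-c(v)}$. The number of those that virtually bound is $O(\varepsilon^{-\lfloor c(v)/2\rfloor})$.
\end{cor}

This contrasts with \cite[Corollary 1.2]{KR}, by which geometric boundaries have full growth type when the systole bound is fixed and $v\to\infty$.

Our second theorem answers Question \ref{quest:KR} negatively for all $v$, under a hypothesis on the ambient manifold. Let $\Qtr$ be the field of all totally real algebraic numbers. The \emph{trace field} of $\matH^m/_\Gamma$, for $m\geq4$, is generated by the numbers $\tr\Ad\gamma$ with $\gamma\in\Gamma$. A \emph{piece} of a hyperbolic manifold is a component obtained by cutting it along a finite, possibly empty, family of disjoint, embedded, finite-volume, totally geodesic hypersurfaces.

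\begin{defn}\label{def:assembled}
A hyperbolic manifold of dimension $m\geq4$ is \emph{$d$-assembled} if it can be cut into pieces, each of them isometric to a piece of a manifold $V$ such that
\begin{enumerate}
\item the trace field of $V$ generates an extension of $\Qtr$ of degree $\leq d$, or
\item $V$ is commensurable with a Coxeter polytope.
\end{enumerate}
\end{defn}

Arithmetic manifolds and their glueings \cite{GPS,BT,GL} have totally real trace field, by Emery and Mila \cite{EM}. These are $1$-assembled, and so are all manifolds built from Coxeter polytopes by colourings, such as those of \cite{KR}. So are Kolpakov's recent examples \cite{K}, whose trace fields are not totally real. We know of no hyperbolic manifold of dimension $\geq4$ in the literature which is not $1$-assembled.

\begin{thm}\label{thm:assembled}
For all $v$, $d$ and $m\geq4$, only finitely many hyperbolic $3$-manifolds of volume $\leq v$ admit a totally geodesic immersion into a $d$-assembled hyperbolic $m$-manifold. In particular, only finitely many of them bound geometrically a $4$-manifold whose double is $d$-assembled.
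\end{thm}

Both theorems come from the Galois conjugates of the holonomy $\rho$ of a long filling. In Section \ref{sec:galois} we show that a definite proportion of the conjugates of the pair $(\rho,\bar\rho)$ are pairs of holonomies of cone-manifolds close to $N$. We also show that such conjugates fill out a real manifold. Its tangent space splits into summands, and a cusp never lies in the same summand as its own complex conjugate. On the other hand, if the filling virtually bounds then the two cone-manifolds have the same volume. This forces each cusp to share a summand with the complex conjugate of some cusp, which must then be a different one; see Section \ref{sec:general}. Theorem \ref{thm:assembled} is proved in Section \ref{sec:assembled}.

Heights were applied to Dehn fillings by Jeon \cite{J}, who proved that filling points have bounded height; see also \cite{AJ,GJ}. Our main tool is the equidistribution theorem of Yuan and Zhang \cite{YZ}. The idea of comparing the limit measures of two different heights goes back to Ullmo \cite{U} and Zhang \cite{Z}, and limits of line bundles were used for equidistribution by K\"uhne \cite{Ku}. The volumes of the Galois conjugates of $\rho$ are the Borel regulators of the Bloch invariant of Neumann and Yang \cite{NY}.

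We do not settle Question \ref{quest:KR} in full. What remains is the case of mirror-paired fillings lying in $4$-manifolds of a new kind, and Remark \ref{rem:sharp} explains why it is of a different nature.

\section{Galois conjugates of Dehn fillings}\label{sec:galois}

We regard $\Qbar$ as a subfield of $\C$, and write $h$ for the absolute logarithmic Weil height.

\subsection{The deformation variety}\label{sec:deformation}

Fix $N$ and $T_1,\ldots,T_k$. Choose a positive basis $\mu_i,\lambda_i$ of $H_1(T_i;\mathbb Z)$, and let $\tau_i$, with $\im\tau_i>0$, be the corresponding cusp shape. A slope is written $s_i=(p_i,q_i)$, with coprime entries.

We recall the theory of hyperbolic Dehn filling from \cite{Th,NZ}; see also \cite{PP} and \cite[Appendix B]{BoP}. For small $u\in\C^k$ there is a hyperbolic structure on $N$, complete at the remaining cusps, whose holonomy $\rho_u$ depends holomorphically on $u$. The complex lengths of $\mu_i$ and $\lambda_i$ are $u_i$ and $v_i(u)$, and the following hold.
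\begin{enumerate}
\item[(D1)] $v_i=u_i\,(\tau_i+O(|u|^2))$. In particular, $v_i/u_i\notin\R$ when $u_i\neq0$.
\item[(D2)] The volume $\calV(u)$ of the structure is real-analytic, and
\[
\calV(u)=\Vol(N)-\tfrac14\sum_i\im\tau_i\,|u_i|^2+O(|u|^4).
\]
\item[(D3)] If $p_iu_i+q_iv_i=2\pi\ii\nu_i$ with non-zero integers $\nu_i$, then the completion is a cone-manifold structure on $N(s)$, with cone angle $2\pi|\nu_i|$ along the $i$-th core.
\item[(D4)] If all slopes are long, these equations have a small solution with all $\nu_i=1$, which tends to $0$ as the slopes get longer. The $i$-th core then has length comparable to $|s_i|^{-2}$. All other closed geodesics are longer than a positive constant depending only on $N$.
\end{enumerate}
A \emph{filling sequence} is a sequence $M_n=N(s^n)$, with $k\geq1$, such that $|s_i^n|\to\infty$ for all $i$. We shall also use the J{\o}rgensen--Thurston theorem \cite[Chapters 5 and 6]{Th}:
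\begin{enumerate}
\item[(JT)] Any infinite set of hyperbolic $3$-manifolds of volume $\leq v$ contains a filling sequence with $\Vol(N)\leq v$.
\end{enumerate}

Let $X$ be the affine variety over $\Q$ of the tuples $(\chi,\alpha_1,\beta_1,\ldots,\alpha_k,\beta_k)$, where $\chi$ is an $\mathrm{SL}_2$-character of $\pi_1(N)$ with traces $\pm2$ on the remaining cusps, and $\alpha_i,\beta_i\in\C^\times$ satisfy
\[
\chi(\mu_i^p\lambda_i^q)=\alpha_i^p\beta_i^q+\alpha_i^{-p}\beta_i^{-q}\quad\text{for all } p,q\in\mathbb Z.
\]
Put $a_i=\alpha_i^2$ and $b_i=\beta_i^2$. A lift of the complete holonomy gives a point $x_0\in X(\C)$. The lifts of the $\rho_u$'s parametrise a whole neighbourhood of $x_0$ by a chart $u\mapsto x(u)$, in which $a_i=e^{u_i}$ and $b_i=e^{v_i}$.

We work in $X\times X$, near the point $z_0=(x_0,\bar x_0)$. Let $J=\{1,\ldots,k,1',\ldots,k'\}$, where primed indices refer to the second factor. Fix a small neighbourhood $\calU$ of $z_0$, made of points $(x(u),\overline{x(w)})$. It has holomorphic coordinates $(u_j)_{j\in J}$, where $u_{i'}=\bar w_i$. For all $j\in J$ we have $a_j=e^{u_j}$ and $b_j=e^{v_j}$, and (D1) holds with $\tau_{i'}=\bar\tau_i$.

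Given unit vectors $e=(e_1,\ldots,e_k)$ in $\R^2$, put $e_{i'}=e_i$ and
\[
A^e_j=e_j\cdot(u_j,v_j)\qquad(j\in J).
\]
By (D1), the functions $A^e=(A^e_j)_{j\in J}$ also form a coordinate system at $z_0$.

For the rest of this section we fix a filling sequence. The holonomy of $M_n$ gives a point $x_n\in X(\Qbar)$, algebraic by rigidity, and $z_n=(x_n,\bar x_n)$ tends to $z_0$. Put $s^n_{i'}=s^n_i$, and let $e^n_j$ be the unit vector in the direction of $s^n_j=(p_j,q_j)$. Up to a subsequence, $e^n\to e^\infty$. We write $A=A^{e^\infty}$.

The equations $a_j^{p_j}b_j^{q_j}=1$, for $j\in J$, hold at $z_n$, and $(a_j,b_j)\neq(1,1)$ there. Both facts are invariant under $\Gal(\Qbar/\Q)$. Hence, at every conjugate of $z_n$ lying in $\calU$, we have
\begin{equation}\label{eq:conj}
u_j\neq0\quad\text{and}\quad p_ju_j+q_jv_j\in2\pi\ii(\mathbb Z\smallsetminus\{0\})\qquad\text{for all } j\in J.
\end{equation}
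In particular, $\re A^{e^n}=0$ at all such conjugates.

\subsection{Small points}\label{sec:small}

We first state the case of the results of Yuan and Zhang that we need. Let $Z$ be a geometrically irreducible affine variety of dimension $r\geq1$ over a number field $K\subset\C$, and let $f_1,\ldots,f_l$ be invertible regular functions on $Z$. For $\alpha\in\R^l$ and an absolute value $|\cdot|_w$, put
\[
g_{\alpha,w}=\max\Big\{0,\ \sum_j\alpha_j\log|f_j|_w\Big\}.
\]
Summing over all places with the usual weights gives a height function $h_\alpha$ on $Z(\Qbar)$. Fix $\alpha^1,\ldots,\alpha^r\in\R^l$. Let $\hat h$ be the sum of the $h_{\alpha^a}$'s, let $g$ be the sum of the $g_{\alpha^a,w}$'s for the standard absolute value of $\C$, and let $H=\sum_jh\circ f_j$. A sequence in $Z(\Qbar)$ is \emph{generic} if all its subsequences are Zariski dense.

\begin{thm}[Yuan--Zhang \cite{YZ}]\label{thm:YZ}
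Suppose that the measure $(dd^cg)^r$ is non-zero on the smooth locus of $Z(\C)$.
\begin{enumerate}
\item There are $c_1,c_2>0$ such that $\hat h\geq c_1H-c_2$ on a non-empty Zariski open subset of $Z$.
\item If $\hat h\to0$ along a generic sequence, then its $\Gal(\Qbar/K)$-orbits equidistribute in $Z(\C)$. On the smooth locus, the limit measure is a positive constant times $(dd^cg)^r$.
\end{enumerate}
\end{thm}

Let us explain how this is contained in \cite{YZ}. For rational $\alpha$, the functions $g_{\alpha,w}$ define a rational multiple of the pull-back, by a monomial in the $f_j$'s, of $\mathcal O_{\mathbb P^1}(1)$ with its Weil metric. This is a nef adelic line bundle. At every place we have
\begin{equation}\label{eq:cauchy}
|g_{\alpha,w}-g_{\alpha',w}|\leq|\alpha-\alpha'|\sum_j\big|\log|f_j|_w\big|.
\end{equation}
So rational approximations of the $\alpha^a$'s converge in the boundary topology of \cite{YZ}, to a nef adelic line bundle $\overline L$ on $Z$ with height function $\hat h$. Its degree is at least the mass of $(dd^cg)^r$, so its geometric part is big. Now (1) is the height inequality of \cite[\S5.3]{YZ}. In the situation of (2), the height of $Z$ is non-negative by nefness, and non-positive by the fundamental inequality \cite[Theorem 5.3.3]{YZ}. Thus (2) is \cite[Theorem 5.4.3]{YZ}.

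We return to the filling sequence, and take the $a_j$'s and $b_j$'s as the functions $f_j$.

\begin{prop}\label{prop:orbits}
After passing to a subsequence, there are a number field $K$ and a complex submanifold $B\subset\calU$ of dimension $r\geq1$, containing $z_0$ and all the $z_n$'s, such that, with $O_n=\Gal(\Qbar/K)\cdot z_n$:
\begin{enumerate}
\item $H(z_n)$ is bounded;
\item in the coordinates $A$, the manifold $B$ is an open subset of a linear subspace defined over $\R$;
\item every point of $B\cap\{\re A=0\}$ is the limit of a sequence of points of $B\cap O_n$;
\item the proportion of $O_n$ lying in $\calU$ has positive lower limit.
\end{enumerate}
\end{prop}

\begin{proof}
Among the Zariski closures in $X\times X$ of the subsequences of $(z_n)$, choose a minimal one $Z$. It is irreducible over $\Qbar$, of some dimension $r\geq1$, and the corresponding subsequence is generic. Let $K$ be a field of definition of $Z$. The analytic germ of $Z(\C)$ at $z_0$ has finitely many irreducible components. We may assume that one of them, $B$, contains all the $z_n$'s.

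A generic linear projection to $\C^r$ is finite on $B$ near $z_0$, and real matrices are Zariski dense among complex ones. We can thus choose a real matrix $\Pi$, and an irreducible representative of $B$, such that $\xi=\Pi A$ is a finite branched covering from $B$ onto a ball in $\C^r$. The singular points of $Z$ in $B$ and the critical points of $\xi$ map into a proper analytic subset of the ball. Such a subset cannot contain an open subset of $\ii\R^r$. Hence there is a point $b\in B$, smooth in $Z$, at which $\xi$ is a coordinate system and $\re\xi(b)=0$.

The components of $\xi$ are real linear combinations of the $u_j$'s and $v_j$'s. Let $\alpha^1,\ldots,\alpha^r$ be their coefficient vectors. Near $b$ we have $g=\sum_a\max\{0,\re\xi_a\}$. Therefore $(dd^cg)^r$ is, near $b$, a positive constant times the Lebesgue measure in the coordinates $\xi$ on the real manifold $S=\{\re\xi=0\}$. So Theorem \ref{thm:YZ} applies.

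If we replace $e^\infty$ by $e^n$ in the definition of the $\alpha^a$'s, all the local terms of $\hat h(z_n)$ vanish, because $a_j^{p_j}b_j^{q_j}=1$ at $z_n$. By \eqref{eq:cauchy}, this gives
\[
\hat h(z_n)\leq o(1)\cdot H(z_n).
\]
Together with Theorem \ref{thm:YZ} (1), this proves (1), and then $\hat h(z_n)\to0$. Hence the orbits $O_n$ converge to a measure $\mu$ which, near $b$, is a multiple of the Lebesgue measure on $S$.

The same reasoning applies to any real matrix $\Pi'$ close to $\Pi$, and the limit measure is again $\mu$. Choose $\Pi'$ so that $\xi'=\Pi'A$ is obtained from $\xi$ by adding $\delta A_j$ to $\xi_a$, for a small $\delta>0$. Comparing the supports of the two expressions for $\mu$, we find that $\re A_j=0$ on $S$. In particular, $\partial A_j/\partial\xi_a$ is real on $S$. Comparing the densities, we find that the Jacobian $1+\delta\,\partial A_j/\partial\xi_a$ is constant on $S$. Being holomorphic, it is constant near $b$.

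This holds for all $j$ and $a$, so $A$ is an affine function of $\xi$ near $b$, with real linear part. Since $B$ is irreducible and $A(z_0)=0$, the function $A$ is real-linear in $\xi$ on all of $B$. This proves (2).

Now $B\cap\{\re A=0\}$ is a real form of $B$, so the other branches of $Z$ meet it in a nowhere dense set. Each of its remaining points can play the role of $b$. Such a point has arbitrarily small neighbourhoods in $Z(\C)$ which lie in $B$ and have positive $\mu$-measure. This proves (3) and (4).
\end{proof}

\subsection{Linked cusps}\label{sec:linked}

Proposition \ref{prop:orbits} concerns the limit directions $e^\infty$. To return to the actual slopes we use the following

\begin{lemma}\label{lem:dense}
Let $Q\subset\R^r$ and $E\subset\R^k$ be compact cubes, and let $G$ be real-analytic near $Q\times E$. There is $\delta>0$ such that, for every $e\in E$, if the zero set of $G(\cdot,e)$ is $\delta$-dense in $Q$ then it is all of $Q$.
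\end{lemma}

\begin{proof}
We use the o-minimal structure $\R_{\mathrm{an}}$; see \cite{DD,vdD}. If the lemma fails, definable choice gives a definable map $\delta\mapsto e(\delta)$ on $(0,1)$ such that the zero set of $G(\cdot,e(\delta))$ is $\delta$-dense and has dimension $<r$. The definable set $\{(y,\delta):G(y,e(\delta))=0\}$ then has dimension $\leq r$, and its frontier contains $Q\times\{0\}$. This is impossible, since the frontier of a non-empty definable set has smaller dimension than the set.
\end{proof}

For $j\in J$, put $\omega_j^n=p_j+q_j\tau_j$, where $(p_j,q_j)=s^n_j$. Thus $\omega^n_{i'}=\overline{\omega_i^n}$. Passing to a subsequence, we assume that for all $j,l\in J$ the arguments of $\omega^n_j/\omega^n_l$ modulo $\pi$ are either all equal or pairwise distinct, as $n$ varies.

\begin{defn}
In the first case, we say that $j$ and $l$ are \emph{linked}.
\end{defn}

This is an equivalence relation on $J$. Note that \emph{$i$ is never linked to $i'$}. Otherwise $2\arg\omega_i^n$ would be constant modulo $\pi$, and $s_i^n$ would take at most two values.

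\begin{prop}\label{prop:arc}
Let $F$ be a real-analytic function on $\calU$ which, for every $n$, vanishes at all the conjugates of $z_n$ lying in $\calU$. Let $i\in\{1,\ldots,k\}$. Then $F$ vanishes on a real-analytic arc through $z_0$ whose tangent vector $\zeta\in\C^J$, in the coordinates $(u_j)$, satisfies
\[
\zeta_i\neq0,\qquad\zeta_j=0\ \text{ for all $j$ not linked to $i$}.
\]
\end{prop}

\begin{proof}
Let $B$ be as in Proposition \ref{prop:orbits}, and choose a real matrix $\Pi$ such that $\Pi A$ is a coordinate system on $B$. For $e$ near $e^\infty$ and $y$ in a small cube $Q\subset\R^r$ centred at $0$, there is a unique point $b(y,e)\in B$ near $z_0$ at which $\Pi A^e=\ii y$. It depends analytically on $(y,e)$, and $b(0,e)=z_0$. Let $G(y,e)$ be the value at $b(y,e)$ of
\[
F^2+\sum_{j\in J}(\re A_j^e)^2.
\]
By \eqref{eq:conj}, every point of $B\cap O_n$ near $z_0$ is of the form $b(y,e^n)$ with $G(y,e^n)=0$. The points $b(y,e^\infty)$ satisfy $\re A=0$, by Proposition \ref{prop:orbits} (2). So, by Proposition \ref{prop:orbits} (3), the zero sets of the functions $G(\cdot,e^n)$ become dense in $Q$. By Lemma \ref{lem:dense}, for all large $n$ both $F$ and $\re A^{e^n}$ vanish on the real $r$-manifold $S_n=b(Q,e^n)$.

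Let $P\subset\C^J$ and $P_n\subset P$ be the tangent spaces of $B$ and $S_n$ at $z_0$. By construction, $P=P_n\oplus\ii P_n$. On $P_n$ we have $\re(\omega_j^n\zeta_j)=0$ for all $j$. In other words, $P_n$ is fixed pointwise by the antilinear involution
\[
\kappa_n\colon(\zeta_j)\longmapsto\big(-\epsilon_j^n\,\bar\zeta_j\big),\qquad\epsilon^n_j=\overline{\omega_j^n}\big/\omega_j^n .
\]
Hence $\kappa_n$ preserves $P$, and its fixed set in $P$ is exactly $P_n$.

Take two large indices $n\neq n'$. The linear map $\kappa_n\kappa_{n'}$ preserves $P$, and is diagonal with entries $\epsilon^n_j/\epsilon_j^{n'}$. Two of these entries are equal exactly when their indices are linked. Therefore the coordinate projection onto the indices linked to $i$ is a polynomial in $\kappa_n\kappa_{n'}$, and preserves $P$. It commutes with $\kappa_n$, so it preserves $P_n$ too.

By \eqref{eq:conj} and (D1), we have $A_i(z_n)\neq0$. As $B$ is linear in the coordinates $A$, the differential $dA_i$ is non-zero on $P$. It is a multiple of $du_i$, so some vector of $P_n$ has non-zero $i$-th coordinate. Let $\zeta$ be its projection onto the indices linked to $i$. Any analytic arc in $S_n$ tangent to $\zeta$ is as required.
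\end{proof}

\section{The general case}\label{sec:general}

In this section we prove Theorem \ref{thm:main} and its corollaries.

\subsection{The obstruction}

The next lemma is Stokes' theorem for the Borel class of degree three. Unlike the $\eta$-invariant used in \cite{LR}, this class can be evaluated on Galois conjugates of the holonomy, and it is multiplicative under finite covers.

\begin{lemma}\label{lem:stokes}
Suppose that $M$ virtually bounds. Let $\rho\colon\pi_1(M)\to\mathrm{PSL}_2(\C)$ be its holonomy, and let $\sigma$ be a field automorphism of $\C$. If $f_1,f_2\colon\widetilde M\to\matH^3$ are Lipschitz maps, equivariant under $\sigma\rho$ and $\sigma\bar\rho$ respectively, then
\[
\int_Mf_1^*\mathrm{vol}+\int_Mf_2^*\mathrm{vol}=0.
\]
\end{lemma}

\begin{proof}
We may assume that $M=\partial W$. Realise $\R^{4,1}$ inside $M_2(\C)\oplus\C=\C^5$ as the sum of the Hermitian matrices and of $\R$, with quadratic form $-\det Y+y^2$. The holonomy of the double $D(W)$ is then a representation $R$ into $\mathrm{SL}_5(\C)$ whose restriction to $\pi_1(M)$ is $(\rho\otimes\bar\rho)\oplus1$. So $\sigma R$ restricts to $(\sigma\rho\otimes\sigma\bar\rho)\oplus1$.

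Let $\mathcal X=\mathrm{SL}_5(\C)/\mathrm{SU}(5)$. Its tangent space at the base point consists of traceless Hermitian matrices, and
\[
\Omega(Y_1,Y_2,Y_3)=\im\tr\big(Y_1[Y_2,Y_3]\big)
\]
defines an invariant, hence closed, $3$-form on $\mathcal X$. The tensor product gives a totally geodesic embedding $\matH^3\times\matH^3\to\mathcal X$, with differential $(Y,Y')\mapsto(Y\otimes1+1\otimes Y')\oplus0$. Taking traces, we see that $\Omega$ restricts to a non-zero multiple of the sum of the two volume forms. We must therefore show that $\int_M(f_1,f_2)^*\Omega=0$.

We first construct a Lipschitz map $f\colon\matH^4\to\mathcal X$ which is equivariant under $\sigma R$. Since $\mathcal X$ is contractible, it suffices to do so over the cusps of $D(W)$. Let $\Delta$ be a cusp group. Then $R(\Delta)$ lies in the semidirect product of a complexified translation group and a finite group. There is also a one-dimensional algebraic torus which scales the former and centralises the latter. These relations between algebraic subgroups are preserved by $\sigma$. Hence $\sigma R(\Delta)\subset U\rtimes\Lambda$, with $U\cong\C^3$ and $\Lambda$ finite, and there is a one-parameter group $d_t$ centralising $\Lambda$ such that conjugation by $d_t^{-1}$ multiplies $U$ by $e^{-t}$.

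Choose a point $o\in\mathcal X$ fixed by $\Lambda$. Choose also a smooth map $\psi\colon\R^3\to U$ which is equivariant for the action of $\Delta$ on the horosphere and its affine action on $U$. The map $f(y,t)=\psi(y)d_t\cdot o$ is equivariant. Its derivative is bounded in the $t$-direction and is $O(e^{-t})$ in the $y$-directions. So it is Lipschitz for the cusp metric $e^{-2t}|dy|^2+dt^2$.

The form $f^*\Omega$ is closed and bounded, and the volumes of the cusp sections of $W$ tend to zero. Stokes' theorem on $W$ thus gives $\int_Mf^*\Omega=0$.

Finally, join $f|_{\widetilde M}$ to $(f_1,f_2)$ by the geodesic homotopy. Since $\mathcal X$ is non-positively curved, all the intermediate maps are uniformly Lipschitz. At depth $t$ in the cusps of $M$ the tracks of the homotopy have length $O(t)$, while the cusp sections have area $O(e^{-2t})$. By Stokes' theorem again, the two maps give the same integral.
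\end{proof}

\begin{cor}\label{cor:volumes}
Suppose that the term $M_n$ of a filling sequence virtually bounds. If $(x(u),\overline{x(w)})\in\calU$ is a conjugate of $z_n$, then $\calV(u)=\calV(w)$.
\end{cor}

\begin{proof}
Write this point as $\sigma z_n$, extend $\sigma$ to $\C$, and let $\rho$ be the holonomy of $M_n$. Irreducible representations are determined by their characters. So, after conjugation in $\mathrm{PSL}_2(\C)$, the restrictions of $\sigma\rho$ and $\sigma\bar\rho$ to $\pi_1(N)$ are $\rho_u$ and $\overline{\rho_w}$.

By \eqref{eq:conj} and (D3), both $u$ and $w$ define cone-manifold structures on $M_n$ whose cone angles are multiples of $2\pi$. These structures are bi-Lipschitz equivalent to the hyperbolic one, and their developing maps are defined on $\widetilde M_n$. Apply Lemma \ref{lem:stokes} to the first developing map, and to the second one followed by complex conjugation. The two integrals are $\calV(u)$ and $-\calV(w)$.
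\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

There are countably many mirrors among $T_1,\ldots,T_k$; enumerate them. If the theorem fails, there are a filling sequence $M_n=N(s^n)$ of virtually bounding manifolds and an index $i$ with the following property: none of the first $n$ mirrors takes $s_i^n$ to a slope $s^n_j$ with $j\neq i$. We pass to subsequences as in Section \ref{sec:galois}.

By Corollary \ref{cor:volumes}, Proposition \ref{prop:arc} applies to $F=\calV(u)-\calV(w)$. By (D2), and since $\im\tau_{j'}=-\im\tau_j$, we have
\[
F=-\tfrac14\sum_{j\in J}\im\tau_j\,|u_j|^2+\text{terms of order}\geq4.
\]
Expanding $F$ along the arc of Proposition \ref{prop:arc}, we get
\[
\sum_{j\text{ linked to }i}\im\tau_j\,|\zeta_j|^2=0,\qquad\zeta_i\neq0.
\]
The term with $j=i$ is positive, so another term is negative. Thus $i$ is linked to a primed index $j'$. We have $j\neq i$, because $i$ is not linked to $i'$.

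It follows that $\arg\omega^n_i+\arg\omega^n_j$ is constant modulo $\pi$. Identify $H_1(T_l;\R)$ with $\C$ by the orientation-preserving similarity $(p,q)\mapsto p+q\tau_l$. We obtain a constant $\eta\in\C^\times$ such that the map $z\mapsto\eta\bar z$, from $H_1(T_i;\R)$ to $H_1(T_j;\R)$, takes the line of $s_i^n$ to the line of $s_j^n$ for every $n$. This map takes three rational lines to rational lines, so a real multiple of it is rational. That multiple is a mirror taking $s_i^n$ to $s_j^n$ for all $n$, which is a contradiction. \qed

\subsection{Proof of Corollaries \ref{cor:finite} and \ref{cor:count}}

Part (1) of Corollary \ref{cor:finite} is the case $k=1$ of Theorem \ref{thm:main}.

For each choice of $N$ and $T_1,\ldots,T_k$ with $\Vol(N)\leq v$, consider the \emph{family} of fillings whose slopes are all so long that Theorem \ref{thm:main} and (D4) apply. There are countably many families. Finitely many of them contain all but finitely many of the manifolds of volume $\leq v$. Otherwise, we could choose distinct manifolds $M_n$ with $M_n$ outside the first $n$ families, contradicting (JT).

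A family with a virtually bounding member has $k\geq2$, by Theorem \ref{thm:main}. By Agol's theorem \cite{A}, a manifold with two cusps has volume $\geq v_8$. The same holds for more cusps, since Dehn filling decreases volume. This proves part (2). Part (3) follows from (D4), because each of the finitely many mirrors involved changes the lengths of slopes by a bounded factor.

We turn to Corollary \ref{cor:count}. By (D4), the $i$-th core has length $\geq\varepsilon$ for a number of slopes $s_i$ comparable to $\varepsilon^{-1}$. For a virtually bounding member of a family, Theorem \ref{thm:main} gives a graph on $\{1,\ldots,k\}$ with no isolated vertex, whose edges are labelled by mirrors in $\Phi$. There are finitely many such labelled graphs, and each has at most $\lfloor k/2\rfloor$ components. The slopes in a component are determined by any one of them. Since $k\leq c(v)$, the upper bound follows.

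For the lower bound, take $N$ with $c(v)$ cusps and $\Vol(N)\leq v$, and fill all its cusps along long slopes. An isometry between two such fillings preserves the cores, by (D4), and so induces a self-homeomorphism of $N$. There are finitely many of these up to homotopy. Hence each manifold arises a bounded number of times. \qed

\section{The assembled case}\label{sec:assembled}

Theorem \ref{thm:assembled} follows by comparing the short geodesics of a $3$-manifold of bounded volume with those of an assembled manifold.

\subsection{Short geodesics}

\begin{prop}\label{prop:short}
For all $v$ and $d$ there is $\varepsilon>0$ with the following property. Let $\gamma$ be a closed geodesic of length $\ell<\varepsilon$ and rotation angle $\theta$ in a hyperbolic $3$-manifold $M$ of volume $\leq v$. Then:
\begin{enumerate}
\item $\theta/\pi$ is irrational;
\item $t=e^{\ell+\ii\theta}$ has degree $>d$ over $\Qtr$;
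\item no properly embedded totally geodesic surface in $M$ crosses $\gamma$ transversely.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that (1) or (2) fails for geodesics of length tending to zero. By (JT) and (D4), we may assume that these are the $i$-th cores of a filling sequence. Since $p_i$ and $q_i$ are coprime, after possibly replacing $t$ by $t^{-1}$ we have
\begin{equation}\label{eq:core}
a_i(z_n)=t^{-q_i},\qquad b_i(z_n)=t^{p_i}.
\end{equation}

(1) If $\theta/\pi$ is rational, then $a_i/a_{i'}$ and $b_i/b_{i'}$ are roots of unity at $z_n$, and hence at its conjugates. So Proposition \ref{prop:arc} applies to
\[
F=\big(\re(u_i-u_{i'})\big)^2+\big(\re(v_i-v_{i'})\big)^2.
\]
The resulting vector $\zeta$ has $\zeta_{i'}=0$, because $i'$ is not linked to $i$. Differentiating along the arc gives $\re\zeta_i=\re(\tau_i\zeta_i)=0$. Hence $\zeta_i=0$, a contradiction.

(2) By \eqref{eq:core} and Proposition \ref{prop:orbits} (1), the product $(|p_i|+|q_i|)\,h(t)$ is bounded, so $h(t)\to0$. If $\sigma z_n\in\calU$, then $u_i$ and $v_i$ are not both imaginary at $\sigma z_n$, by \eqref{eq:conj} and (D1). Hence $|\sigma t|\neq1$. By Proposition \ref{prop:orbits} (4), this happens for a set of $\sigma\in\Gal(\Qbar/\Q)$ of Haar measure at least some $\delta>0$ independent of $n$.

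Let $c$ denote complex conjugation. Each $\sigma^{-1}c\sigma$ fixes $\Qtr$ pointwise, and $t$ has at most $d$ conjugates over $\Qtr$. So there is one such conjugate $t'$ such that, for a set of $\sigma$'s of measure $\geq\delta/d$, we have $\sigma^{-1}c\sigma(t)=t'$ and $|\sigma t|\neq1$. For these $\sigma$'s,
\[
\sigma(tt')=|\sigma t|^2\in\R_{>0}\smallsetminus\{1\}.
\]
Thus $tt'$ is not a root of unity, its height is at most $2h(t)\to0$, and a proportion $\geq\delta/d$ of its conjugates are real. This contradicts Bilu's theorem \cite{B}: the conjugates of a sequence of algebraic numbers, other than $0$ and roots of unity, with heights tending to zero equidistribute on the unit circle.

(3) A properly embedded totally geodesic surface $\Sigma\subset M$ has finite area. Miyamoto \cite{Mi} showed that the area of the totally geodesic boundary of a hyperbolic $3$-manifold is at most a universal constant times its volume. Cutting $M$ along $\Sigma$, we conclude that the area of $\Sigma$ is bounded in terms of $v$. If $\Sigma$ crosses $\gamma$ transversely, it contains an embedded disc whose radius is that of the Margulis tube of $\gamma$. This radius tends to infinity as $\ell\to0$.
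\end{proof}

\subsection{Proof of Theorem \ref{thm:assembled}}

By (JT), all but finitely many manifolds $M$ of volume $\leq v$ contain a closed geodesic $\gamma$ of length $\ell$ as small as we wish. We take $\ell$ so small that Proposition \ref{prop:short} applies with $m(m+1)d$ in place of $d$, and that $2\ell$ is less than the Margulis constant of $\matH^m$. Suppose that $M$ has a totally geodesic immersion into a $d$-assembled $m$-manifold.

The preimage in $M$ of a cutting hypersurface is either all of $M$ or a properly embedded totally geodesic surface, possibly empty. By Proposition \ref{prop:short} (3), the image of $\gamma$ does not cross any of these hypersurfaces transversely. So $\gamma^2$ lies in a single piece; the square takes care of one-sided hypersurfaces. We obtain a manifold $V$ as in Definition \ref{def:assembled} and a loxodromic element $g\in\pi_1(V)$ of translation length $2\ell$, whose rotational part $O$ has $e^{2\ii\theta}$ as an eigenvalue.

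Suppose that $V$ satisfies condition (1) of the definition. The number $t^2$ is an eigenvalue of $\Ad g$, whose characteristic polynomial has degree $m(m+1)/2$ and coefficients in the trace field of $V$. Hence $t$ has degree at most $m(m+1)d$ over $\Qtr$, contradicting Proposition \ref{prop:short} (2).

Suppose now that $V$ is commensurable with a Coxeter polytope. If $V$ is arithmetic, its trace field is totally real \cite[\S1]{EM} and the previous case applies. Otherwise, by Margulis' theorem \cite{Ma}, the commensurator $\Gamma$ of $\pi_1(V)$ is discrete. It contains both $g$ and the reflection group of the polytope.

The endpoints of the axis of $g$ are not parabolic fixed points, so the axis is not contained in one copy of the polytope. It therefore crosses transversely the fixed hyperplane of some reflection $r\in\Gamma$. At the crossing point, both $g$ and $r$ have displacement less than the Margulis constant. Hence $\langle g,r\rangle$ is virtually nilpotent, so $r$ preserves the axis, and its hyperplane is orthogonal to the axis. The element $grgr\in\Gamma$ then fixes the axis pointwise and acts on its normal space by $O^2$. Since $\Gamma$ is discrete, $O$ has finite order. So $\theta/\pi$ is rational, contradicting Proposition \ref{prop:short} (1). \qed

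\subsection{Conclusion and remarks}

By Theorems \ref{thm:main} and \ref{thm:assembled}, an infinite family as in Question \ref{quest:KR} would have to contain a sequence of mirror-paired fillings. Moreover, for each $d$, all but finitely many of the doubled $4$-manifolds would fail to be $d$-assembled. We close with three remarks.

\begin{rem}\label{rem:sharp}
Mirror-paired fillings cannot be excluded by a cobordism invariant. Take a non-orientable hyperbolic $3$-manifold with a torus cusp, fill that cusp along longer and longer slopes, and pass to orientation double covers. The resulting manifolds $M_n$ have bounded volume and satisfy the conclusion of Theorem \ref{thm:main}. Each has a free orientation-reversing isometric involution. Hence $M_n$ bounds geometrically as soon as it embeds geodesically in a hyperbolic $4$-manifold: cut along $M_n$ and, if two boundary components remain, close one of them with the involution, as in \cite{KRiS}. A complete negative answer to Question \ref{quest:KR} would thus provide a hyperbolic $3$-manifold that does not embed geodesically. To our knowledge, no such manifold is known.
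\end{rem}

\begin{rem}
The identity of Lemma \ref{lem:stokes} also holds if $M$ is commensurable with its own mirror image, by an orientation-reversing isometry between two of its finite covers. Since this identity is all that we used, Theorem \ref{thm:main} and its corollaries hold for such manifolds too.
\end{rem}

\begin{rem}
The proofs do not extend to orbifolds. For the $(n,0)$-fillings of a cusp the direction of the slope is constant, so $i$ is linked to $i'$. Indeed, the $(n,0)$-fillings of the figure-eight knot are amphichiral, although they come from filling a single cusp.
\end{rem}

\end{document}
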